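\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\mf}{\mathfrak}
\newcommand{\bs}{\backslash}
\newcommand{\ov}{\overline}
\newcommand{\Sch}{\mathscr S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ex}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}

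\begin{document}

\title[Exact transfer of periods]{Exact transfer under theta lifting of automorphic periods associated to nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wang has shown that global theta lifting relates the non-vanishing of the periods attached to two nilpotent orbits which correspond under the moment maps. We prove the quantitative form of this theorem: the correspondence of vectors which matches the two global periods also matches the two canonical local periods, at finite and archimedean places alike. A formula of Ichino--Ikeda type for one period is therefore equivalent to such a formula for the other, with an explicit ratio of constants. We treat all non-zero nilpotent orbits in the image of the moment map and symplectic-orthogonal dual pairs of all sizes, under a bound on exponents which is weaker than temperedness.
\end{abstract}

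\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One may ask of an automorphic period whether it vanishes, and also how large it is. The expected answer to the second question \cite{II,LM,SV,BZSV} compares the absolute square of the period with a product of canonical local periods. These are regularised integrals of matrix coefficients or, where such integrals diverge, densities in a Plancherel formula.

For theta lifts, the first question was treated for all nilpotent orbits at once by Wang \cite{W}, following the local work of Gomez and Zhu \cite{GZ,Zh}. Let $(G,G')$ be a symplectic-orthogonal dual pair, and let $\gamma,\gamma'$ be nilpotent orbits related by the moment maps. Their centralisers contain a second dual pair $(L,L')$. Take cuspidal representations $\pi$ of $G$ and $\tau'$ of $L'$, with theta lifts $\pi'$ to $G'$ and $\tau$ to $L$. Wang expresses the $\gamma'$-period $P'$ of $(\pi',\tau')$ as an integral of the $\gamma$-period $P$ of $(\pi,\tau)$, and concludes that $P'\ne0$ if and only if $P\neq0$ \cite[Theorems 4.5--4.7]{W}. Petersson norms and local periods do not enter his formula.

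Here we address the second question for the same orbits. For a large finite set $S$ of places, let $\cC_S(P)$ be the square of the norm of $P$ with respect to the product of the local periods at $S$. When $|P|^2$ is proportional to that product, $\cC_S(P)$ is the constant which the conjectures express by $L$-values. We show that the same vectors match both the global and the local periods (Theorem \ref{thm:main}). In particular
\begin{equation}\label{eq:intro}
\cC_S(P')\,|\cR_S(\pi')|=\mathsf v_S^2\;\cC_S(P)\,|\cR_S(\tau)|,
\end{equation}
and proportionality for $P$ is equivalent to proportionality for $P'$. Here $\mathsf v_S$ is a volume, and $\cR_S(\pi')$, $\cR_S(\tau)$ are the standard $L$-values, suitably normalised, of the two Rallis inner product formulas. Wang's equivalence says that the two sides of \eqref{eq:intro} vanish together.

Two hypotheses beyond those of \cite{W} are used, both to give the terms a meaning. The lifts must be square-integrable and satisfy the Rallis formula, as cuspidal lifts do. The components at $S$ must satisfy the condition (E) of Section \ref{sec:local}. It holds if the representation on the smaller member of each dual pair is tempered, and it allows non-tempered representations too. Outside (E) we define no local periods and claim nothing, except that a weaker condition suffices when $L$ is trivial (Theorem \ref{thm:descent}).

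The paper is arranged as follows. Section \ref{sec:notation} fixes notation and states the results we use. In Section \ref{sec:key} we prove that the isomorphism of Gomez and Zhu is an isometry, with no hypothesis on the orbit, the dual pair or the place (Theorem \ref{thm:key}). Section \ref{sec:relate} deduces the identity of local periods (Theorem \ref{thm:local}) and then the global results. Section \ref{sec:examples} contains examples.

\vskip 5pt

Comparisons of this kind are known for particular orbits of hook type.
\begin{itemize}
\item Furusawa and Morimoto \cite{FM} compare special Bessel periods with metaplectic Whittaker periods. Xue \cite{Xue} compares Fourier--Jacobi periods of corank at most one with the periods of \cite{II}.
\item Lapid, Mao and Morimoto \cite[Sections 12--13]{LMM} compare Whittaker periods on symplectic and even orthogonal groups.
\item The closest work is that of Gan and Wang \cite{GW2}, which builds on \cite{GG,GWan}. For the regular orbit $\gamma'$ of a symplectic group and a split even orthogonal group $G$, over a $p$-adic field with $p\ne2$, they prove our Theorem \ref{thm:key} and deduce a Plancherel formula. They then apply it to global periods, and record the archimedean analogue as an expectation. Section \ref{sec:outer} follows their use of \cite{Sa}.
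\end{itemize}

Two arguments allow us to treat all orbits and all places together. One is a bound for regularised unipotent integrals which is uniform along the centraliser of the orbit. The other uses Weyl symbols to reduce the isometry to Witt's theorem, with no induction on the orbit.

\section{Notation and preliminaries}\label{sec:notation}

Let $k$ be a number field, $\A$ its ring of adeles and $\psi$ a non-trivial character of $k\bs\A$. Put $[G]=G(k)\bs G(\A)$. In local statements we fix a place $v$ and write $G$ for $G(k_v)$. As in \cite{W}, a symplectic group is tacitly replaced by its metaplectic cover when necessary. The functions we integrate descend to the linear group.

Representations are smooth. At archimedean places they are Fr\'echet of moderate growth, and tensor products are completed. The letter $\nu$ denotes a continuous seminorm which may vary from line to line. At finite places every seminorm is continuous, and constants may depend on the level of the vectors or functions involved. The letter $\delta$ denotes an arbitrarily small positive number.

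Adelic groups carry Tamagawa measures. Local measures come from $\psi_v$ and invariant volume forms over $k$; one normalisation is fixed in Section \ref{sec:geometry}. For a finite set $S$ of places, the measure away from $S$ is the one complementary to the product of the local measures at $S$.

\subsection{Dual pairs and nilpotent orbits}
Let $(V,B)$ and $(V',B')$ be an orthogonal and a symplectic space, in either order, with isometry groups $G,G'$. Put $\epsilon=1$ if $V$ is orthogonal and $\epsilon=-1$ otherwise. Give $W=\Hom(V,V')$ the symplectic form $\ip{w_1,w_2}=\Tr(w_1w_2^*)$, where $B'(wx,x')=B(x,w^*x')$. On $\g$ and $\g'$ put $\kappa(X,Y)=\frac12\Tr(XY)$.

An $\mf{sl}_2$-triple $\gamma$ in $\g$, with nilpositive element $e$ and neutral element $h$, grades $V$ and $\g$. Let $M$ and $M_\gamma$ be the centralisers of $h$ and $\gamma$, and put
\[
U=\exp\g_{\le-1},\qquad U^+=\exp\g_{\le-2},\qquad \chi_\gamma(\exp X)=\psi(\kappa(e,X))\quad(X\in\g_{\le-2}).
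\]
Let $\omega_\gamma$ be the Heisenberg--Weil representation of $M_\gamma U$ on which $U^+$ acts by $\chi_\gamma$. Primes denote the same objects for $G'$.

Fix $\gamma'\neq0$ in the image of the moment map $w\mapsto ww^*$. By \cite[Section 3.2]{Zh} and \cite[Proposition 2.3]{W}, there are a triple $\gamma$ and an element $T\in W$ with
\[
T^*T=e,\qquad TT^*=e',\qquad T(V_j)\subset V'_{j+1},
\]
such that $T:V_j\to V'_{j+1}$ is bijective for $j>0$ and $V_L=\ker T\subset V_0$ is non-degenerate. Let $V_{L'}$ be the space of $\gamma'$-invariants in $V'$. Let $L,L'$ be the isometry groups of $V_L,V_{L'}$, and put $H=LU$, $H'=L'U'$. The stabiliser of $T$ in $G$ is $L$. Set
\[
\ell=\dim V'-\dim V+\epsilon,\qquad p=\#\{\text{parts $\ge2$ of the partition of }\gamma'\}\ge1 .
\]
The $\mf{sl}_2$-modules $V_L^\perp$ and $V_{L'}^\perp$ both have $p$ irreducible summands, and their dimensions differ by $p$. Hence the analogue of $\ell$ for $(L,L')$ is $\ell-p$, and as $L$-modules
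\begin{equation}\label{eq:slice}
\g_0\oplus\g_{-1}\cong\mf l\oplus V_L^{\oplus p}\oplus(\text{trivial}).
\end{equation}
The same holds with primes. We call $G$ the \emph{smaller} member of $(G,G')$ if $\ell\ge0$, and $G'$ otherwise. We call $L'$ the smaller member of $(L,L')$ if $\ell\le p$, and $L$ otherwise.

\subsection{Weil representations}\label{sec:weil}
Let $\omega$ and $\omega_L$ be the Weil representations for $W$ and $W_L=\Hom(V_L,V_{L'})$. The Heisenberg operators satisfy $\rho(x)\rho(y)=\psi(\frac12\ip{x,y})\rho(x+y)$. The pair $(h,h')$ grades $W$, with $T\in W_1$. Realise $\omega$ on $\Sch(W_{>0},\Omega)$, where $\Omega$ is the Weil representation for $W_0$ and $y\in W_{<0}$ acts by the multiplier $x\mapsto\psi(\ip{x,y})$. Let $\ev_T$ be evaluation at $T$. We use two facts from \cite[Proposition 6.5]{GZ} and \cite[Proposition 3.8]{Zh}; see also \cite[Lemmas 4.2 and 4.4]{W}.
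\begin{itemize}
\item[(W1)] There is a unitary identification $\Omega=\ov\omega_\gamma\otimes\omega_L\otimes\omega_{\gamma'}$ for which $\ev_T$ is $H\times H'$-equivariant.
\item[(W2)] Locally, every smooth $H$-equivariant function $G\to\Omega$ with compact support modulo $H$ has the form $g\mapsto\ev_T(\omega(g)\phi)$.
\end{itemize}
For $\phi\in\omega$ and $\eta\in\ov\omega_{\gamma'}$, let
\[
\Phi(g)\in\ov\omega_\gamma\otimes\omega_L
\]
be the contraction of $\ev_T(\omega(g)\phi)$ with $\eta$. A subscript on $\Phi$, or on any similar object, refers to data with that subscript.

\subsection{Periods}
Let $\pi,\tau'$ be irreducible square-integrable cuspidal representations of $G(\A),L'(\A)$. We omit the complex conjugations of \cite{W}, so that all maps are linear. Thus $\pi'$ is spanned by the functions $\theta(\phi,f)=\int_{[G]}\theta(\phi)(g,\cdot)f(g)\,dg$ with $f\in\pi$, and $\tau$ by the analogous functions $\theta_L(\varphi,t')$ with $\varphi\in\omega_L$, $t'\in\tau'$. Put
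\[
E=\pi\otimes\ov\omega_\gamma\otimes\tau,\qquad E'=\pi'\otimes\ov\omega_{\gamma'}\otimes\tau' .
\]
Realise the middle factors by theta series. The periods $P$ on $E$ and $P'$ on $E'$ are the integrals of the product of the three functions over $[H]$ and $[H']$. To $d=\phi\otimes\eta\otimes f\otimes t'$ attach
\[
\xi'(d)=\theta(\phi,f)\otimes\eta\otimes t'\in E',\qquad
\Psi(g)=\theta_L(\Phi(g),t')\in\ov\omega_\gamma\otimes\tau .
\]
Wang's formula \cite[Theorem 4.5]{W} reads
\begin{equation}\label{eq:wang}
P'(\xi'(d))=\int_{H(\A)\bs G(\A)}P\big(\pi(g)f\otimes\Psi(g)\big)\,dg .
\end{equation}
At almost all places, the function $\Phi_v$ of the unramified data is supported on $H(k_v)K_v$, where $K_v=G(\mf o_v)$, and its value on $K_v$ is the unramified vector \cite[Section 4.7]{W}.

\subsection{Size functions}\label{sec:size}
Work locally, and let $\|g\|\ge1$ be a matrix norm. By the Cartan decomposition, $g\in G$ equals, up to bounded factors on both sides, an element $a$ of a split torus with eigenvalues $t_i^{\pm1}$ and $1$, where $|t_1|\ge|t_2|\ge\dots\ge1$. For an algebraic representation $R$ put
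\[
D_R(g)=\prod_\lambda\max(1,|\lambda(a)|)^{1/2},
\]
where $\lambda$ runs over the weights of the torus in $R$, with multiplicity. We use the same notation for other reductive groups. The function $D_R$ is comparable to a fixed power of the norm of $g$ on $\bigwedge^\bullet R$, so it is compatible with restriction to reductive subgroups.

The following facts are standard; see \cite[Section 1.5]{BP} and \cite[Chapter II]{Wal}. In Cartan coordinates the Haar measure is $\ll D_\g^2$. Harish-Chandra's function $\Xi_G$ equals $D_\g^{-1}$ up to powers of $1+\log\|g\|$. If $w_0(g)=\Xi_G(g)(1+\log\|g\|)^{-N}$ with $N$ large, then
\begin{equation}\label{eq:HC}
\int_Uw_0(um)\,du\ll\Xi_M(m)\qquad(m\in M_\gamma);
\end{equation}
here the modulus character of $MU$ is trivial on $M_\gamma$. Finally, a Schr\"odinger model adapted to the torus shows that
\begin{equation}\label{eq:weilbound}
|\ip{\rho(x)\omega(s)\phi_1,\phi_2}|\le\nu(\phi_1)\nu(\phi_2)D_W(s)^{-1}\qquad(x\in W,\ s\in\mathrm{Sp}(W)).
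\end{equation}
This applies equally to $\omega_L$, $\omega_\gamma$ and $\omega_{\gamma'}$.

A unitary representation of $G$ has \emph{exponent at most} $b\ge0$ if for every $\delta$
\[
|\ip{gf_1,f_2}|\le\nu(f_1)\nu(f_2)\,D_\g(g)^{-1}D_V(g)^{2b+\delta}.
\]
Tempered representations have exponent $0$. By a \emph{family} $\sigma_\lambda$ we mean the representations parabolically induced from a fixed irreducible tempered representation of a Levi subgroup, twisted by $\prod|\det|^{\lambda_i}$. In the compact picture their matrix coefficients satisfy this bound with $b=\max|\mathrm{Re}\,\lambda_i|$, locally uniformly in $\lambda$.

\section{Key computation}\label{sec:key}

This section is local. Our aim is to compute
\[
\int_{U'}\ip{\omega(u')\phi_1,\phi_2}\ip{u'\eta_1,\eta_2}\,du' .
\]
The integral may diverge, so we first regularise it.

\subsection{Regularisation}\label{sec:reg}
We write this subsection for $(G,\gamma)$; it applies equally to $(G',\gamma')$. A \emph{weight} is a positive function $w$ on $G$ with $w(xgy)\le C_0(\|x\|\|y\|)^{N_0}w(g)$. At an archimedean place, $C_w(G)$ is the space of smooth functions all of whose left and right derivatives are $O(w)$. At a finite place it consists of the functions which are $O(w)$ and bi-invariant under a compact open subgroup, their level.

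We say that $F_n\to F$ \emph{boundedly} if the sequence is bounded in $C_w(G)$, has a common level if $v$ is finite, and converges locally uniformly with all derivatives. Smoothing characteristic functions on both sides gives $\iota_n\in C_c^\infty(G)$ with $0\le\iota_n\le1$ and $\iota_nF\to F$ boundedly for all $F$.

Let $m\in M_\gamma$. A measure $\cD$ on $G$, supported in $Um$, is \emph{equivariant} if
\[
\cD\big(F(u_1\,\cdot\,u_2)\big)=\chi_\gamma(u_1u_2)\cD(F)\qquad(u_1,u_2\in U^+).
\]
Put $r_m(g)=\max_{i\ge0}\|{\wedge^i}g\|/\|{\wedge^i}m\|$.

\begin{lem}\label{lem:S}
Fix $w$, an integer $N\ge1$, and a level if $v$ is finite. For each $m\in M_\gamma$ there is a linear operator $\mathsf S$ on $C_w(G)$, continuous for bounded convergence, such that
\begin{itemize}
\item[(a)] $\cD(\mathsf SF)=\cD(F)$ for all compactly supported $F$ and all equivariant $\cD$;
\item[(b)] $|\mathsf SF(g)|\le\nu(F)\,w(g)\,r_m(g)^{-N}$ for $g\in Um$.
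\end{itemize}
Here $\nu(F)=C\max_\partial\sup|\partial F|/w$. The constant $C$ and the finitely many derivatives $\partial$ are independent of $m$, and depend on $w$ only through $C_0,N_0$.
\end{lem}

\begin{proof}
For any algebraic representation $R$, the map $[R(e),\cdot\,]$ is injective on the part of $\End(R)$ of negative degree. Both cases rest on this.

\underline{Archimedean case.} Regard $G$ as a real group. Write $d\chi_\gamma=i\kappa_0(e,\cdot)$ with $\kappa_0$ a real non-degenerate invariant form. Let $X_a$, $X^a$ be homogeneous bases of $\g$, dual for $\kappa_0$. Let $\mathsf L_X\varphi$ and $\mathsf R_X\varphi$ be the derivatives of $\varphi(e^{tX}g)$ and $\varphi(ge^{tX})$ at $t=0$. Invariance of $\sum X^a\otimes X_a$ gives
\[
\sum_aR(g)R(X^a)\,\mathsf R_{X_a}\varphi(g)=\sum_aR(X^a)R(g)\,\mathsf L_{X_a}\varphi(g).
\]
For $\varphi\in C_c^\infty(G)$ put $Z(\varphi)=\cD(\varphi R)$, a matrix. For $X\in\g_{\le-2}$, equivariance gives
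\[
Z(\mathsf R_X\varphi)=Z(\varphi)\big(d\chi_\gamma(X)-R(X)\big),\qquad
Z(\mathsf L_X\varphi)=\big(d\chi_\gamma(X)-R(X)\big)Z(\varphi).
\]
Applying $\cD$ to the previous identity, we obtain
\begin{multline*}
i[Z(\varphi),R(e)]=Z(\varphi)C_1-C_2Z(\varphi)\\
+\sum_{\deg X^a\le1}\Big(R(X^a)Z(\mathsf L_{X_a}\varphi)-Z(\mathsf R_{X_a}\varphi)R(X^a)\Big),
\end{multline*}
where $C_1,C_2$ are constant matrices of degree $0$.

Let $Z_j$ be the component of degree $j$. Since $\cD$ is a measure on $Um$, we have $Z_j=0$ for $j>0$ and $Z_0(\varphi)=\cD(\varphi)R(m)$. In degree $j+2$, the identity expresses $[Z_j(\varphi),R(e)]$ through the $Z_{j'}$ with $j'>j$. By descending induction, each entry of $Z(\varphi)$ is $\cD(\partial\varphi)$ for some $\partial\in U(\g)\otimes U(\g)$ which is a fixed linear function of $R(m)$.

Use Hilbert--Schmidt norms and take $R=(\bigwedge^iV)^{\otimes2N}$, with the tensor power over $\mathbb R$. Then $\|{\wedge^i}g\|^{2N}$ is a combination of entries of $R(g)$, and $\|R(m)\|\asymp\|{\wedge^i}m\|^{2N}$. So the function
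\[
q_m(g)=\sum_i\|{\wedge^i}g\|^{2N}/\|{\wedge^i}m\|^{2N}
\]
satisfies $\cD(q_m\varphi)=\cD(\partial_m\varphi)$, where $\partial_m$ stays in a bounded subset of a finite-dimensional space. Each derivative of $q_m$ is $O(q_m)$, uniformly in $m$. Thus $\mathsf SF=\partial_m(F/q_m)$ has the required properties.

\underline{Finite case.} We use the lattices of \cite{MW}. Let $q$ be the residue characteristic. Choose a graded lattice $\Lambda=\bigoplus\Lambda_j$ in $\g$, so small that $\exp\Lambda$ is a group contained in the level and the non-linear Campbell--Hausdorff terms map $\Lambda\times\Lambda$ to $q\Lambda$. Let $t$ be the value at $q^n$ of the cocharacter defined by $h$, and put
\[
\Lambda^{(n)}=\Ad(t)q^n\Lambda=\bigoplus_jq^{n(1+j)}\Lambda_j,\qquad K=\exp\Lambda^{(n)} .
\]
Then $\exp X\mapsto\psi(\kappa(e,X))$ is a character of $K$, provided $\psi(\kappa(e,\Lambda))=1$, as we may assume. With $J=K\cap U^+$ we have $K=J\exp\Lambda^{(n)}_{\ge-1}$. The second factor lies in the level, and the character is trivial on it.

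Let $\mathsf SF(g)$ be the mean of $F(j_1gj_2)\ov\chi_\gamma(j_1j_2)$ over $J\times J$. Then (a) holds, and $\mathsf SF$ transforms on both sides by our character of $K$. If $\mathsf SF(g)\ne0$, then $g$ intertwines this character. Dualising the lattices and conjugating by $t$, we find that $g_1=t^{-1}gt$ satisfies $\Ad(g_1)X_1=X_2$ for some $X_1,X_2\in e+q^n\Lambda^\perp$.

Suppose that $g\in Um$, so that $g_1\in Um$. For $R=\bigwedge^iV$ write $R(g_1)=R(m)+Y$, with $Y$ of negative degree. As $m$ commutes with $e$,
\[
\|Y\|\ll\|[Y,R(e)]\|=\|[R(g_1),R(e)]\|\ll|q|^n\|R(g_1)\|.
\]
Fix $n$ large, independently of $m$. Then $\|R(g_1)\|\le2\|R(m)\|$. So $r_m$ is uniformly bounded on the support of $\mathsf SF$ in $Um$, which gives (b).
\end{proof}

\begin{prop}\label{prop:reg}
Let $F\in C_w(G)$ and $m\in M_\gamma$. Let $c$ be a bounded continuous function on $Um$ which transforms by $\ov\chi_\gamma$ under $U^+$. The limit
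\[
\int_U^*F(um)c(um)\,du=\lim_n\int_U(\iota_nF)(um)c(um)\,du
\]
exists and is continuous in $F$ for bounded convergence. With $\nu$ as in Lemma \ref{lem:S}, its absolute value is at most
\[
\nu(F)\,\sup|c|\;w(m)\,D_\g(m)D_{\g_0}(m)^{-1}\|m\|^\delta .
\]
The limit $\int^*_{U^+}F\ov\chi_\gamma$ likewise exists and is continuous, and $\int_U^*=\int_{U^+\bs U}\int^*_{U^+}$.
\end{prop}

\begin{proof}
If $g\in Um$, then $\wedge^im$ is the component of degree $0$ of $\wedge^ig$. Thus $1\ll\|{\wedge^i}g\|/\|{\wedge^i}m\|\le r_m(g)$. The Cartan coordinates of $g$ and $m$ therefore agree up to a power of $r_m(g)$. So $g=xmy$ with $\|x\|,\|y\|\ll r_m(g)^{O(1)}$. Apply this to the weight $w/w_0$ and use \eqref{eq:HC}. For $N$ large,
\[
\int_Uw(um)r_m(um)^{-N}du\ll\frac{w(m)}{w_0(m)}\int_Uw_0(um)\,du\ll w(m)\frac{D_\g(m)}{D_{\g_0}(m)}\|m\|^\delta .
\]
By Lemma \ref{lem:S} and dominated convergence, the limit is the absolutely convergent integral of $c\,\mathsf SF$, and it is continuous as stated. The same $\mathsf S$ serves for every coset of $U^+$ in $Um$. This gives the remaining assertions by Fubini's theorem.
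\end{proof}

So $\int^*$ is the only extension of the integral from $C_c^\infty(G)$ which is continuous for bounded convergence. For tempered functions this way of regularising is that of \cite{BP}. At a finite place the proof shows that $\int^*_{U^+}$ is the integral over any sufficiently large compact open subgroup, that is, the stable integral of \cite{LM}.

\subsection{A fibre of the moment map}\label{sec:geometry}
Put $\mf n=\g'_{\le-2}$, and define $\mu:W\to\mf n^*$ by $\mu(w)(X)=\kappa(ww^*-e',X)$. Let
\[
\Sigma=\mu^{-1}(0)=\{w: ww^*\in e'+\g'_{\le1}\}.
\]
The next lemma is a form of the relation between Hamiltonian spaces discussed in \cite{GW1}.

\begin{lem}\label{lem:geom}
The map $\mu$ is submersive along $\Sigma$. Over every extension of $k$, the map $(g,w)\mapsto g^{-1}\cdot w$ induces a bijection
\[
H\bs\big(G\times(T+W_{\le0})\big)\longrightarrow\Sigma .
\]
The orbit $M\cdot T$ equals $\Sigma\cap W_1$, and so is closed.
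\end{lem}

\begin{proof}
Let $w\in\Sigma$. If $X\in\mf n$ annihilates the image of $d\mu_w$, then $Xw=0$, so $[X,ww^*]=0$. The component of $X$ of highest degree then commutes with $e'$. Its degree is negative, so $X=0$.

The map $ww^*$ is injective on $V'_{<0}$, because its leading term $e'$ is. For $y_1,y_2\in V'_{<0}$ we have $B(w^*y_1,w^*y_2)=B'(e'y_1,y_2)$. By Witt's theorem we may move $w$ by $G$ so that $w^*=T^*$ on $V'_{<0}$. If $w\in W_1$, an element of $M$ suffices.

Put $z=w-T$. As $z^*$ kills $V'_{<0}$, we have $z(V)\subset V'_{\le0}$. So $z(V_j)\subset V'_{\le j}$ for $j\ge0$. If $j<0$, an element of $V_j$ is $T^*y=w^*y$ with $y\in V'_{j-1}$, and $z$ sends it to $(ww^*-e')y\in V'_{\le j}$. Hence $z\in W_{\le0}$, and $z=0$ if $w\in W_1$. Clearly $T+W_{\le0}\subset\Sigma$. This proves surjectivity and the last assertion.

If $w\in T+W_{\le0}$, then $w^*V'_{\le j-1}=V_{\le j}$ for $j<0$. So an element of $G$ which takes one such $w$ to another lies in $MU$. Its component in $M$ fixes $T$, so it lies in $H$.
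\end{proof}

Both varieties in the lemma are smooth, so the bijection is an isomorphism over $k$. Let $d_\Sigma w$ be the Leray measure, the quotient of the self-dual measure on $W$ by the measure on $\mf n^*$ dual to that of $\mf n$. Compare it with $dg\,dz$, where $dz$ is the measure on $W_{\le0}$ complementary to that of $W_{>0}$. Both are $G$-invariant and come from nowhere vanishing volume forms over $k$. A nowhere vanishing polynomial on $T+W_{\le0}$ is constant. So the ratio is $|c|_v$ for one $c\in k^\times$, independent of $v$.

We scale the volume form of $G$ so that $c=1$. This does not change the adelic measure. On $U^{+\prime}\bs U'\cong\g'_{-1}$ we use the self-dual measure.

\begin{rem}\label{rem:decay}
Each coset in $H\bs G$ has a representative $g=mk$, with $m\in M$ and $k$ in a fixed compact set. Up to a character of $m$,
\[
\ev_T(\omega(g)\phi)=\Omega(m)\big[(\omega(k)\phi)(m^{-1}\cdot T)\big].
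\]
Since $M\cdot T$ is closed, $\Phi$ has compact support modulo $H$ at a finite place. At an archimedean place, semi-algebraic choice gives representatives with $\|m\|$ bounded by a polynomial in $\|m^{-1}\cdot T\|$. We fix such measurable, locally bounded representatives. In both cases $\int_{H\bs G}\nu(\Phi(g))\|g\|^Ndg<\infty$ for all $\nu$ and $N$.
\end{rem}

\subsection{The computation}
\underline{Step 1:} We pass to Weyl symbols; compare \cite{Ho}. The Wigner function $a\in\Sch(W)$ of $(\phi_1,\phi_2)$ is defined by
\[
\ip{\rho(x)\phi_1,\phi_2}=\int_Wa(w)\psi(\ip{w,x})\,dw .
\]
This identifies $\omega\otimes\ov\omega$ with $\Sch(W)$. Fourier inversion on $W_{<0}$ gives
\begin{equation}\label{eq:marginal}
\ip{\ev_T\omega(g)\phi_1,\ev_T\omega(g)\phi_2}=\int_{W_{\le0}}a\big(g^{-1}\cdot(T+z)\big)\,dz .
\end{equation}
For $u\in U^{+\prime}$ put $\mathsf c(u)=2(u-1)(u+1)^{-1}$. We claim that
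\begin{equation}\label{eq:symbol}
\ip{\omega(u)\phi_1,\phi_2}=\int_Wa(w)s(w)\,dw,\qquad s(w)=\psi\big(\tfrac12\ip{\mathsf c(u)w,w}\big).
\end{equation}
Indeed, let $O$ be the operator with symbol $s$. The operators $\rho(ux)O$ and $O\rho(x)$ have symbols $\psi(\ip{w,ux})s(w+ux/2)$ and $\psi(\ip{w,x})s(w-x/2)$. These agree because $\mathsf c(u)(u+1)=2(u-1)$. So $O$ is a multiple of $\omega(u)$.

In a Schr\"odinger model refining that of Section \ref{sec:weil}, $\omega(u)\phi(x)=\psi(q(x))\phi(u_1x)$ with $q$ quadratic and $u_1$ unipotent. The symbol of this operator at $0$ is $|\det((1+u_1)/2)|^{-1}=1$. This proves \eqref{eq:symbol}.

\underline{Step 2:} The matrix coefficient $g'\mapsto\ip{\omega(g')\phi_1,\phi_2}$ extends to a continuous map $a\mapsto F_a$ from $\Sch(W)$ to $C_1(G')$. Hence
\[
\mathcal T(a)=\int^*_{U^{+\prime}}F_a(u)\ov\chi_{\gamma'}(u)\,du
\]
is a tempered distribution on $W$. The map $\mathsf c:U^{+\prime}\to\mf n$ is a measure-preserving isomorphism of varieties. Since $\mathsf c(\exp X)=X+O(X^3)$, we have $\chi_{\gamma'}(u)=\psi(\kappa(e',\mathsf c(u)))$. Thus \eqref{eq:symbol} becomes
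\begin{equation}\label{eq:fourier}
F_a(u)\ov\chi_{\gamma'}(u)=\int_Wa(w)\,\psi\big(\mu(w)(\mathsf c(u))\big)\,dw .
\end{equation}
Suppose that $a$ has compact support in the open set where $\mu$ is submersive. Then \eqref{eq:fourier} is the Fourier transform of the test function $\mu_*a$. So the integral defining $\mathcal T(a)$ converges absolutely, and $\mathcal T(a)=\int_\Sigma a\,d_\Sigma w$.

\underline{Step 3:} We show that $\mathcal T$ is supported on $\Sigma$. At a finite place there are arbitrarily large compact open subgroups $J\subset U^{+\prime}$ with $\mathsf c(J)$ a lattice: conjugate a deep congruence subgroup by the cocharacter of $h'$. If the support of $a$ misses $\Sigma$, the integral of \eqref{eq:fourier} over a large such $J$ is zero.

At an archimedean place let $X\in\mf n$ and $\mu_X(w)=d\psi(\mu(w)(X))$. Let $\partial_X$ be the vector field on $U^{+\prime}$ which equals $X$ in the coordinate $\mathsf c$. By \eqref{eq:fourier}, $F_{\mu_Xa}\ov\chi_{\gamma'}=\partial_X(F_a\ov\chi_{\gamma'})$. The field $\partial_X$ is polynomial and has divergence zero. So $\partial_X\varphi=\sum_i\mathsf R_{X_i}(q_i\varphi)$ for a basis $X_i$ of $\mf n$ and polynomials $q_i$, which we extend to $G'$. On $U^{+\prime}$ we get
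\[
F_{\mu_Xa}=\sum_i\big(\mathsf R_{X_i}-d\chi_{\gamma'}(X_i)\big)(q_iF_a).
\]
The regularised integral of $(\mathsf R_{X_i}-d\chi_{\gamma'}(X_i))F$ against $\ov\chi_{\gamma'}$ vanishes for compactly supported $F$, hence for every $F$ in every $C_w(G')$. Therefore $\mu_X\mathcal T=0$ for all $X$, as required.

\underline{Step 4:} By Steps 2 and 3 and Lemma \ref{lem:geom}, $\mathcal T$ agrees with the positive measure $d_\Sigma w$ on $C_c^\infty(W)$. So this measure is tempered, and the two agree on $\Sch(W)$. Lemma \ref{lem:geom} and \eqref{eq:marginal} now give
\[
\int^*_{U^{+\prime}}\ip{\omega(u)\phi_1,\phi_2}\ov\chi_{\gamma'}(u)\,du=\int_{H\bs G}\ip{\ev_T\omega(g)\phi_1,\ev_T\omega(g)\phi_2}\,dg .
\]
Replace $\phi_1$ by $\omega(u')\phi_1$, multiply by the Schwartz function $\ip{u'\eta_1,\eta_2}$, and integrate over $u'\in U^{+\prime}\bs U'$. By (W1) and Schur orthogonality for the Heisenberg group, the right side becomes $\int_{H\bs G}\ip{\Phi_1(g),\Phi_2(g)}\,dg$.

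\subsection{Result of the key computation}
Translating the first datum by $(g,l')$, we have proved the following.

\begin{thm}\label{thm:key}
At every place, for all $\phi_i\in\omega$, $\eta_i\in\ov\omega_{\gamma'}$, $g\in G$ and $l'\in L'$,
\[
\int^*_{U'}\ip{\omega(g,u'l')\phi_1,\phi_2}\ip{u'l'\eta_1,\eta_2}\,du'
=\int_{H\bs G}\ip{\omega_L(l')\Phi_1(xg),\Phi_2(x)}\,dx .
\]
\end{thm}

We denote the common value by $\mathcal K(g,l')$.

\section{Relating two periods}\label{sec:relate}

We work locally until Section \ref{sec:global}. The plan is to integrate $\mathcal K$ against
\[
m_\pi(g)=\ip{gf_1,f_2}\qquad\text{and}\qquad m_{\tau'}(l')=\ip{l't'_1,t'_2}.
\]

\subsection{Convergence}
Let $\varsigma$ be a representation of $L$ with an invariant Hermitian form whose matrix coefficients are bounded by seminorms times a function $w_L$. For $F\in C_w(G)$ and $y_i\in\ov\omega_\gamma\otimes\varsigma$ put
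\[
I(F;y_1,y_2)=\int_L\int_U^*F(ul)\ip{ul\,y_1,y_2}\,du\,dl .
\]
By Proposition \ref{prop:reg}, \eqref{eq:weilbound} and \eqref{eq:slice}, the inner integral is at most $\nu(F)\nu(y_1)\nu(y_2)$ times the value at $l$ of
\begin{equation}\label{eq:major}
w\,D_\g\,D_{\mf l}^{-1}\,D_{V_L}^{-p+\delta}\,w_L .
\end{equation}
If \eqref{eq:major} is integrable on $L$, then $I$ is jointly continuous, and is continuous in $F$ for bounded convergence. This is so if $w$ and $w_L$ are the bounds for exponents $b$ and $b'$ with $2b+2b'<p$. The same holds for the analogous integral $I'$ over $H'$.

\begin{lem}\label{lem:unfold}
Suppose that \eqref{eq:major} is integrable. Let $\Psi_1,\Psi_2:G\to\ov\omega_\gamma\otimes\varsigma$ be smooth, $H$-equivariant, and decreasing as in Remark \ref{rem:decay}. Then
\[
\int_GF(g)\int_{H\bs G}\ip{\Psi_1(xg),\Psi_2(x)}\,dx\,dg
=\iint I\big(F(x_2^{-1}\cdot x_1);\Psi_1(x_1),\Psi_2(x_2)\big)\,dx_1dx_2,
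\]
with $x_1,x_2\in H\bs G$, whenever the integral over $G$ converges absolutely.
\end{lem}

\begin{proof}
For compactly supported $F$, substitute $g=x_2^{-1}ulx_1$. In general apply this to $\iota_nF$ and use dominated convergence. On the right this is allowed because the seminorms of $(\iota_nF)(x_2^{-1}\cdot x_1)$ grow polynomially in $x_1,x_2$, uniformly in $n$. At a finite place the $x_i$ stay in a compact set.
\end{proof}

For $g\in G$ and $s>0$, let $n(s)$ be the number of Cartan coordinates with $\log|t_i|>s$. Define $n'(s)$ likewise for $g'\in G'$, and write
\[
\ex{Q}=\exp\Big(-\frac12\int_0^\infty Q(n(s),n'(s))\,ds\Big).
\]
This is integrable over the product of the Cartan chambers if $Q\ge\delta(n+n')$ on pairs of non-negative integers. Counting the pairs of logarithmic eigenvalues separated by $s$ gives
\begin{gather*}
D_V^{-1}=\ex{n},\qquad D_\g^{-1}=\ex{n(\dim V-n-\epsilon)},\\
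D_W^{-1}=\ex{n(\dim V'-n')+n'(\dim V-n)}.
\end{gather*}
Consequently
\begin{equation}\label{eq:square}
D_W^{-1}D_\g D_{\g'}=\ex{(n-n')^2+\ell(n-n')},
\end{equation}
and the same holds for $(L,L')$ with $\ell-p$ in place of $\ell$.

\begin{lem}\label{lem:conv}
Let $\pi$ and $\tau'$ have exponents at most $b$ and $b'$. Let $w$ and $w'$ be the corresponding bounds for their matrix coefficients. Consider
\[
\int_{G\times L'}|\mathcal K|\,w\,w'\qquad\text{and}\qquad
\int_{L\times L'}w\,D_\g D_{\mf l}^{-1}D_{V_L}^{-p+\delta}\,D_{W_L}^{-1}\,w' .
\]
Both converge if $2b<\ell+1$, $2b'<p-\ell+1$ and $2b+2b'<p$. If $l'$ is fixed and not integrated, the first inequality suffices. If the other variable is fixed, the second suffices.
\end{lem}

\begin{proof}
By \eqref{eq:weilbound}, the functions $\ip{\omega(g,\cdot)\phi_1,\phi_2}$ on $G'$ are bounded for the weights $D_W(g,\cdot)^{-1}$, uniformly in $g$. The constants $C_0,N_0$ of these weights do not depend on $g$. The left side of Theorem \ref{thm:key} and Proposition \ref{prop:reg} give
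\[
|\mathcal K(g,l')|\ll D_W(g,l')^{-1}D_{\g'}(l')D_{\mf l'}(l')^{-1}D_{V_{L'}}(l')^{-p+\delta}.
\]
Insert the Haar densities and use \eqref{eq:square}, for $(G,G')$ in the first integral and for $(L,L')$ in the second. Both integrands are $\ll\ex{Q-\delta(n+n')}$ with the same polynomial
\[
Q=(n-n')^2+(\ell-2b)n+(p-\ell-2b')n' .
\]
Since $j^2\ge|j|$ for integers $j$,
\[
Q\ge(\ell+1-2b)(n-n')_++(p-\ell+1-2b')(n'-n)_++(p-2b-2b')\min(n,n').
\]
All the assertions follow.
\end{proof}

\subsection{Local periods}\label{sec:local}
Let $\pi,\pi',\tau,\tau'$ be irreducible unitary representations of $G,G',L,L'$, with non-zero theta maps $\theta:\omega\otimes\pi\to\pi'$ and $\theta_L:\omega_L\otimes\tau'\to\tau$. We impose the following condition.

\begin{itemize}
\item[(E)] The representation on the smaller member of $(G,G')$ has exponent at most $b$, and that on the smaller member of $(L,L')$ has exponent at most $b'$, where
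\[
2b<|\ell|+1,\qquad 2b'<|\ell-p|+1,\qquad 2b+2b'<p .
\]
If $\ell<0$, then $\pi'$ is a member $\sigma_\lambda$ of a family, with $|\mathrm{Re}\,\lambda_i|\le b$. If $\ell>p$, the same is true of $\tau$, with $b'$ in place of $b$.
\end{itemize}
Tempered representations on the two smaller groups satisfy (E). If $p\ge2$, the inequalities hold as soon as $b,b'<\frac12$.

Fix inner products on $\pi$ and $\tau'$. An invariant Hermitian form on $\pi'$, definite of either sign, is \emph{normalised} if
\begin{equation}\label{eq:N+}
\ip{\theta(\phi_1,f_1),\theta(\phi_2,f_2)}=\int_G\ip{g\phi_1,\phi_2}\ip{gf_1,f_2}\,dg
\end{equation}
when $G$ is the smaller member, and
\begin{equation}\label{eq:N-}
\sum_f\ip{\theta(\phi_1,f),f_1'}\ov{\ip{\theta(\phi_2,f),f'_2}}=\int_{G'}\ip{g'\phi_1,\phi_2}\ov{\ip{g'f'_1,f'_2}}\,dg'
\end{equation}
when $G'$ is. Here $f$ runs over an orthonormal basis of $\pi$. The right sides are the local doubling integrals, and they converge by (E) and \eqref{eq:square}. The same definition applies to $\tau$, with $(L',L)$ in place of $(G,G')$. We assume that $\pi'$ and $\tau$ carry normalised forms.

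Define $E$, $E'$, $\Psi$ and $\xi'(d)$ as in the global case. The vectors $\xi'(d)$ span a dense subspace of $E'$. Put
\[
\xi(d)=f\otimes\Psi ,
\]
and extend $\xi,\xi'$ to finite sums of data. We evaluate a continuous $H$-invariant form on $E$ at $\xi(d)$ by evaluating it at $\int_{H\bs G}\pi(g)f\otimes\Psi(g)\,dg$, which converges in $E$ by Remark \ref{rem:decay}.

\begin{rem}\label{rem:dense}
These integrals, together with the vectors $x\xi-\xi$ for $x\in H$ and $\xi\in E$, span a dense subspace of $E$. Indeed, by (W2) we may concentrate $\Phi$ near the identity coset with any prescribed value there. So a continuous invariant functional which kills all the integrals is zero. Hence an identity or inequality between continuous invariant forms holds on $E$ if it holds at all $\xi(d)$.
\end{rem}

\begin{definition}
For $\ell\ge0$ and $\ell\le p$ respectively, the \emph{local periods} on $E$ and $E'$ are
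\[
\alpha(\xi_1,\xi_2)=\int_L\int^*_U\ip{ul\,\xi_1,\xi_2}\,du\,dl,\qquad
\alpha'(\xi'_1,\xi'_2)=\int_{L'}\int^*_{U'}\ip{u'l'\xi'_1,\xi'_2}\,du'dl' .
\]
The period $\alpha$ for $\ell<0$, and the period $\alpha'$ for $\ell>p$, are the Plancherel densities of Definition \ref{def:density}.
\end{definition}

\subsection{The range $0\le\ell\le p$}
Suppose only that $\ell\ge0$ and $2b<\ell+1$. The integral \eqref{eq:N+}, with $\phi_1$ translated by $g'$, converges absolutely in $C_w(G')$ for $w=\|g'\|^N$ with $N$ large. It therefore commutes with $\int_{U'}^*$. With $\zeta'=\theta(\phi,f)\otimes\eta$, we get
\begin{equation}\label{eq:left}
\int^*_{U'}\ip{u'l'\zeta_1',\zeta_2'}\,du'=\int_G\mathcal K(g,l')m_\pi(g)\,dg .
\end{equation}
Now put $l'=1$, and apply Lemma \ref{lem:unfold} to $\Phi_1,\Phi_2$, with $\varsigma=\omega_L$ and $F=m_\pi$. Lemma \ref{lem:conv} supplies the convergence. The result is that Fourier--Jacobi coefficients commute isometrically with theta lifting:

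\begin{prop}\label{prop:FJ}
Suppose that $\ell\ge0$, that $\pi$ has exponent at most $b<(\ell+1)/2$, and that \eqref{eq:N+} holds. Put $\zeta=\int_{H\bs G}\pi(g)f\otimes\Phi(g)\,dg\in\pi\otimes\ov\omega_\gamma\otimes\omega_L$. Then
\[
\int^*_{U'}\ip{u'\zeta'_1,\zeta'_2}\,du'=\int_L\int^*_U\ip{ul\,\zeta_1,\zeta_2}\,du\,dl .
\]
\end{prop}

Next suppose only that $\ell\le p$ and $2b'<p-\ell+1$. The normalisation of $\tau$, the right side of Theorem \ref{thm:key} and Remark \ref{rem:decay} give
\begin{equation}\label{eq:right}
\int_{H\bs G}\ip{\Psi_1(xg),\Psi_2(x)}\,dx=\int_{L'}\mathcal K(g,l')m_{\tau'}(l')\,dl' .
\end{equation}

Finally let $0\le\ell\le p$, and assume (E). The matrix coefficients of $\tau$ are bounded by $w_L=\int_{L'}D_{W_L}^{-1}w'$. By Lemma \ref{lem:conv} the majorant \eqref{eq:major} is integrable, so $\alpha$ converges. By \eqref{eq:left} and the same lemma, $\alpha'$ converges at the $\xi'(d)$. Using \eqref{eq:left}, Fubini's theorem, \eqref{eq:right} and Lemma \ref{lem:unfold} in turn, we obtain
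\begin{equation}\label{eq:middle}
\alpha'(\xi'(d_1),\xi'(d_2))=\int_{G\times L'}\mathcal K\,m_\pi\,m_{\tau'}=\alpha(\xi(d_1),\xi(d_2)).
\end{equation}

\subsection{The ranges $\ell<0$ and $\ell>p$}\label{sec:outer}
We treat the two ranges together, with the following notation.
\[
\begin{array}{c|c|c}
 & \ell<0 & \ell>p\\ \hline
(A,A^\flat,\varpi) & (G',G,\omega) & (L,L',\omega_L)\\
(\sigma_*,\sigma_*^\flat) & (\pi',\pi) & (\tau,\tau')\\
x & \phi\otimes\eta\otimes t' & \phi\otimes\eta\otimes f\\
{[x]} & \Psi & \zeta'\\
\ip{[x_1],[x_2]} & \int_{H\bs G}\ip{\Psi_1,\Psi_2} & \int^*_{U'}\ip{u'\zeta'_1,\zeta'_2}\\
Y & \ov\omega_{\gamma'}\otimes\tau' & \pi\otimes\ov\omega_\gamma\\
z(x)\in\varpi\otimes Y & x & \zeta
\end{array}
\]
Let $\mathcal J$ be the span of the $[x]$. It is a Hermitian $A^\flat$-module, and the period still to be defined is a form on $\mathcal J\otimes\sigma_*^\flat$.

By \eqref{eq:square}, the functions $F(a)=\ip{a\varphi_1,\varphi_2}$, for $\varphi_i\in\varpi$, lie in the Harish-Chandra Schwartz space of $A$. We use the resulting decomposition of $\varpi$ \cite[Section 3]{Sa}; see also \cite[Theorem A.5]{HLS} for positivity. Each irreducible tempered $\sigma$ of $A$ has a partner $\sigma^\flat$, which is zero or an irreducible unitary representation of $A^\flat$, and a map $\theta_\sigma:\varpi\otimes\sigma^\flat\to\sigma$ satisfying \eqref{eq:N-}. By Howe duality the non-zero $\sigma^\flat$ are pairwise inequivalent. Put
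\begin{equation}\label{eq:Fsigma}
F_\sigma(a)=\Tr\int_AF(a_1a)\sigma(a_1^{-1})\,da_1=\sum_s\ip{a\theta_\sigma(\varphi_1,s),\theta_\sigma(\varphi_2,s)},
\end{equation}
where $s$ runs over an orthonormal basis of $\sigma^\flat$. The second equality is the trace of \eqref{eq:N-}. Then $F=\int F_\sigma\,d\sigma$, for the Plancherel measure $d\sigma$ of $A$.

The next definition follows \cite[Section 17]{SV}.

\begin{definition}\label{def:density}
A \emph{Plancherel density} for $\mathcal J$ is a collection of sesquilinear forms $\beta_\sigma$ on $\mathcal J\otimes\sigma^\flat$, invariant under $A^\flat$ in each variable, with these properties for all $j_1,j_2\in\mathcal J$.
\begin{itemize}
\item[(i)] The forms $\beta_\sigma(j_1\otimes\cdot\,,j_2\otimes\cdot)$ make up a measurable field of trace class, with integrable trace norm.
\item[(ii)] Their trace $J_\sigma(j_1,j_2)$, extended additively to reducible $\sigma$, is continuous along each family $\sigma_\lambda$ for imaginary $\lambda$.
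\item[(iii)] $\ip{j_1,j_2}=\int J_\sigma(j_1,j_2)\,d\sigma$.
\end{itemize}
If $\sigma_*$ is tempered, the local period is $\beta_{\sigma_*}$. If $\sigma_*=\sigma_\lambda$ is not, it is the invariant form of trace class whose trace is the holomorphic continuation of $J$ to $\lambda$.
\end{definition}

There is at most one density. Indeed, suppose that forms satisfying (i) and (ii) have $\int J_\sigma(aj_1,j_2)\,d\sigma=0$ for all $a\in A^\flat$. As $A^\flat$ is of type I and the $\sigma^\flat$ are inequivalent, the forms in (i) vanish almost everywhere. Every tempered $\sigma$ occurs in a family induced from a discrete series, and the Plancherel measure has full support on such a family. By (ii) and linear independence of matrix coefficients, the forms vanish everywhere.

We now construct the density. For $F\in C_w(A)$ and $y_i\in Y$, put
\[
\Lambda(F;y_1,y_2)=
\begin{cases}I'(F;y_1,y_2)&\text{if }\ell<0,\\
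\int_LF(l)\int_U^*\ip{ul\,y_1,y_2}\,du\,dl&\text{if }\ell>p.\end{cases}
\]
Here $w$ is the bound for the exponent of $\sigma_*$ in (E). By \eqref{eq:major} and $2b+2b'<p$, the functional $\Lambda$ is jointly continuous, and continuous in $F$ for bounded convergence. Inserting matrix coefficients for $F$ gives forms, also denoted by $\Lambda$, on $\varpi\otimes Y$ and on each $\sigma\otimes Y$. On $\sigma_*\otimes Y$ this form is the local period already defined by an integral. On $\varpi\otimes Y$ we have
\begin{equation}\label{eq:Lambda}
\Lambda(z(x_1),z(x_2))=\ip{[x_1],[x_2]},
\end{equation}
by \eqref{eq:right} at $g=1$ if $\ell<0$, and by Proposition \ref{prop:FJ} if $\ell>p$. Define
\begin{equation}\label{eq:beta}
\beta_\sigma(x_1\otimes s_1,x_2\otimes s_2)=\Lambda\big(\theta_\sigma(z(x_1),s_1),\theta_\sigma(z(x_2),s_2)\big).
\end{equation}
This is $A^\flat$-invariant in each variable. We check (i)--(iii). All our bounds are by continuous seminorms, so we may take $z(x_i)=\varphi_i\otimes y_i$.

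By \cite{CHH}, each seminorm in $C_w(A)$ of $\ip{a\theta_\sigma(\varphi_1,s_1),\theta_\sigma(\varphi_2,s_2)}$ is bounded, uniformly in tempered $\sigma$, by a finite sum of products
\[
\|\theta_\sigma(X_1\varphi_1,s_1)\|\,\|\theta_\sigma(X_2\varphi_2,s_2)\| .
\]
Here the $X_i$ lie in the enveloping algebra of $A$, or are scalars at a finite place. The operator $\theta_\sigma(\varphi,\cdot)$ is Hilbert--Schmidt, and the integral over $\sigma$ of its squared Hilbert--Schmidt norm is $\|\varphi\|^2$. The Cauchy--Schwarz inequality gives (i).

The same estimate shows that the sum \eqref{eq:Fsigma} and the integral $\int F_\sigma\,d\sigma$ converge absolutely in $C_w(A)$. Hence $J_\sigma=\Lambda(F_\sigma;y_1,y_2)$, and (iii) follows from \eqref{eq:Lambda}.

By (E) and \eqref{eq:square}, all derivatives of $F$ are integrable against $w$. Together with the bound for families in Section \ref{sec:size}, this shows that $\lambda\mapsto F_{\sigma_\lambda}$, defined by the trace in \eqref{eq:Fsigma}, is holomorphic and locally bounded in $C_w(A)$. This holds on a neighbourhood of the tube allowed in (E). So $\Lambda(F_{\sigma_\lambda};y_1,y_2)$ is holomorphic there, which gives (ii).

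If $[x_1]=0$, the uniqueness argument above shows that $\beta_\sigma(x_1\otimes\cdot\,,\cdot)=0$ for all tempered $\sigma$, and likewise in the second variable. So the $\beta_\sigma$ descend to $\mathcal J\otimes\sigma^\flat$ and form the Plancherel density.

If $\sigma_*$ is not tempered, \eqref{eq:Fsigma} still holds for it, by \eqref{eq:N-}. Applied to derivatives of $\varphi$, it gives $\sum_s\nu(\theta_{\sigma_*}(\varphi,s))^2<\infty$ for every $\nu$. So \eqref{eq:beta} is of trace class at $\sigma_*$, and its trace $\Lambda(F_{\sigma_*};y_1,y_2)$ is the holomorphic continuation of $J$. By the identity theorem, $\beta_{\sigma_*}$ also descends to $\mathcal J\otimes\sigma_*^\flat$.

Thus \eqref{eq:beta} at $\sigma_*$ has one local period on its left and the other on its right. With \eqref{eq:middle}, we have proved:

\begin{thm}\label{thm:local}
Let $v$ be any place. Assume \textup{(E)}, and give $\pi'$ and $\tau$ normalised forms. Then for every value of $\ell$ both local periods exist, and
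\[
\alpha'\big(\xi'(d_1),\xi'(d_2)\big)=\alpha\big(\xi(d_1),\xi(d_2)\big)\qquad\text{for all }d_1,d_2 .
\]
\end{thm}

\subsection{The global identity}\label{sec:global}
Return to the global setting, and suppose that $\pi'$ and $\tau$ are non-zero and square-integrable. By Howe duality and \cite[Corollary 7.1.3]{KR} they are irreducible, and $\theta,\theta_L$ are tensor products of local theta maps.

Let $S$ be a finite set of places, containing the archimedean ones, outside which everything is unramified and the statement after \eqref{eq:wang} holds. From now on all vectors have their fixed unramified components outside $S$. Let $\mathsf v_S$ be the volume of the image of $K^S=\prod_{v\notin S}K_v$ in $H(\A^S)\bs G(\A^S)$. Factor the Petersson products of $\pi$ and $\tau'$ over $v\in S$. Assume (E) at each $v\in S$, and consider the condition
\begin{itemize}
\item[(R)] for $v\in S$, the representations $\pi'_v$ and $\tau_v$ have normalised forms.
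\end{itemize}
Under (R), the Petersson product of $\pi'$ is a non-zero real number $\cR_S(\pi')$ times the product of the normalised forms. Define $\cR_S(\tau)$ likewise.

If $\pi'$ is cuspidal, then (R) for $\pi'$ is the Rallis inner product formula \cite{KR,Ya,GQT}, applied to the lift from the smaller member $A$ of the pair. When $A=G'$ one also uses that a cuspidal theta lift lifts back to its source \cite{Mo,JS}. That formula gives
\begin{equation}\label{eq:rallis}
\cR_S(\pi')=2^{j}\,\vol(K_A^S)\,\frac{L^S\big(\frac{|\ell|+1}2,\sigma\big)}{\mathsf b^S(|\ell|/2)} .
\end{equation}
Here $\sigma$ is the representation on $A$, and $L^S$ is its standard $L$-function with the quadratic twist attached to the dual pair. The function $\mathsf b^S$ is the normalising factor of the doubling method, and $2^j$ is the constant in the Siegel--Weil formula. The same applies to $\tau$. If $L'$ is trivial, (R) for $\tau$ is obvious and $\cR_S(\tau)=\vol[L]$.

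Let $\alpha_S$ and $\alpha'_S$ be the products over $v\in S$ of the local periods, formed from the Petersson products. A local period is proportional to each of the inner products from which it is formed. So in terms of the periods of Theorem \ref{thm:local},
\[
\alpha_S=\cR_S(\tau)\prod_{v\in S}\alpha_v,\qquad \alpha'_S=\cR_S(\pi')\prod_{v\in S}\alpha'_v .
\]
Let $\cC_S(P)\in[0,\infty]$ be the infimum of the constants $c$ with $|P(\xi)|^2\le c\,|\alpha_S(\xi,\xi)|$ for all $\xi$. Define $\cC_S(P')$ likewise. We arrive at our main result.

\begin{thm}\label{thm:main}
Let $\gamma'\ne0$ be in the image of the moment map, and let $\pi,\tau'$ be cuspidal. Suppose that their lifts $\pi',\tau$ are non-zero and cuspidal, or more generally non-zero, square-integrable and subject to \textup{(R)}. Assume \textup{(E)} at the places of $S$. Then for all $d,d_1,d_2$,
\[
P'(\xi'(d))=\mathsf v_S\,P(\xi(d)),\qquad
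\frac{\alpha'_S(\xi'(d_1),\xi'(d_2))}{\cR_S(\pi')}=\frac{\alpha_S(\xi(d_1),\xi(d_2))}{\cR_S(\tau)} .
\]
Consequently:
\begin{itemize}
\item[(a)] $\cC_S(P')\,|\cR_S(\pi')|=\mathsf v_S^2\,\cC_S(P)\,|\cR_S(\tau)|$.
\item[(b)] One has $|P(\xi)|^2=c\,\alpha_S(\xi,\xi)$ for all $\xi$ if and only if $|P'(\xi')|^2=c'\alpha'_S(\xi',\xi')$ for all $\xi'$, where
\[
c'\,\cR_S(\pi')=\mathsf v_S^2\,c\,\cR_S(\tau).
\]
\end{itemize}
\end{thm}

\begin{proof}
The first identity is \eqref{eq:wang} with the integration outside $S$ carried out. The second is the product over $v\in S$ of Theorem \ref{thm:local}. By Remark \ref{rem:dense} and the density of the $\xi'(d)$, the statements (a) and (b) need only be tested at the vectors $\xi(d)$ and $\xi'(d)$. There they follow from the two identities.
\end{proof}

No local multiplicity one is used. Without it the constants in (a) may be infinite, but the two identities of the theorem hold all the same.

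\subsection{Fourier--Jacobi coefficients}
Suppose that $V_L=0$, which is the case of \cite{GZ}. Then $\ell\ge p-1\ge0$, and we may dispense with $\tau'$. Let $P$ and $P'$ now be the integrals over $[U]$ and $[U']$ alone, on $\pi\otimes\ov\omega_\gamma$ and $\pi'\otimes\ov\omega_{\gamma'}$. Let the local periods be $\int_U^*$ and $\int^*_{U'}$.

Formula \eqref{eq:wang} holds with $\Phi$ in place of $\Psi$: this is the stage reached in \cite[Section 4.3]{W}, before integration over $[L']$. The preceding proof, with Proposition \ref{prop:FJ} in place of Theorem \ref{thm:local}, gives:

\begin{thm}\label{thm:descent}
Suppose that $V_L=0$ and that $\pi$ and $\pi'\neq0$ are cuspidal. Suppose that $\pi_v$ has exponent at most $b<(\ell+1)/2$ for $v\in S$. Then the conclusions of Theorem \ref{thm:main} hold for the Fourier--Jacobi coefficients $P$ and $P'$, with $\cR_S(\tau)$ replaced by $1$.
\end{thm}

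\section{Examples}\label{sec:examples}

\subsection{Bessel and Fourier--Jacobi periods}
Let $\gamma'$ have partition $[r,1^a]$ with $r\ge2$, so that $p=1$. Let $\ell\in\{0,1\}$, and let all four representations be cuspidal and tempered. One of the periods is a Bessel period and the other is a Fourier--Jacobi period.

Put $\Delta_A=\vol(K_A^S)^{-1}$, and write $c=\mathcal L\Delta_G/\Delta_L$ and $c'=\mathcal L'\Delta_{G'}/\Delta_{L'}$. Here $\mathsf v_S=\Delta_L/\Delta_G$. Up to a power of $2$, the factor $\mathsf b^S$ in \eqref{eq:rallis} is $\Delta$ of the other member of the pair. So, up to a power of $2$, Theorem \ref{thm:main}(b) reads
\[
\mathcal L'\cdot L^S\big(\tfrac{1+\ell}2,\pi\big)=\mathcal L\cdot L^S\big(1-\tfrac\ell2,\tau'\big).
\]
This transfers formulas of the shape conjectured in \cite{II,Liu,Xue} in both directions and in every corank.

\subsection{Whittaker and Shalika periods}
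Suppose that the partition of $\gamma'$ has no part equal to $1$. Then $L'$ is trivial, $\tau$ consists of the constant functions, and $P$ is a period of $\pi$ alone. The partitions $[2a]$ and $[2^a]$ are of this kind.

If $\ell<0$, Section \ref{sec:outer} gives the Plancherel formula for $L^2(LU\bs G,\ov\omega_\gamma)$ in terms of the tempered dual of $G'$. For the regular orbit it extends the formula of \cite{GW2} to archimedean and dyadic places, and to non-split $G$. For all these orbits, Theorem \ref{thm:main} converts an Euler factorisation of $P'$ into one of $P$ whose local factors are the Plancherel densities.

\subsection{Iterated lifts}
Let $\pi_0,\dots,\pi_r$ be cuspidal representations of groups $G_0,\dots,G_r$, each the theta lift of the one before. Suppose that orbits $\gamma_i$ are given, that each step from $\gamma_{i-1}$ to $\gamma_i$ has $V_L=0$, and that the integers $\ell_i$ of the steps are non-decreasing. The partition of $\gamma_r$ is that of $\gamma_0$ with $r$ columns added, and in general is not a hook. Suppose also that $\pi_0$ has exponent less than $(\ell_1+1)/2$ at $S$.

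For $0\le\beta\le\ell+1$ and integers $n,n'\ge0$ we have
\begin{align*}
(n-n')^2+\ell(n-n')-\beta n&=(n-n')(n-n'+\ell-\beta)-\beta n'\\
&\ge-\max(\beta,\ell-1)\,n' .
\end{align*}
By \eqref{eq:square} and \eqref{eq:N+}, the lift of a representation of exponent at most $b<(\ell+1)/2$ therefore has exponent at most $\max(b,(\ell-1)/2)$. So Theorem \ref{thm:descent} applies at every step, although the $\pi_i$ need not be tempered.

If the $\gamma_0$-coefficient of $\pi_0$ satisfies $|P_0|^2=c_0\alpha_S$, we conclude that the $\gamma_r$-coefficient of $\pi_r$ satisfies
\[
|P_r(\xi)|^2=c_0\prod_{i=1}^r\frac{\vol(K^S_{G_{i-1}})\,\mathsf b_i^S(\ell_i/2)}{2^{j_i}L^S\big(\frac{\ell_i+1}2,\pi_{i-1}\big)}\cdot\alpha_S(\xi,\xi).
\]
For regular $\gamma_0$, the hypothesis on $\pi_0$ is a formula of Lapid--Mao type. For a character $\pi_0$ of an anisotropic orthogonal group and $\gamma_0=0$, it holds trivially, with $c_0=\vol[G_0]^{-1}$.

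\end{document}
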